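\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\vH}{\mathcal H}
\newcommand{\vN}{\mathcal N}
\newcommand{\vE}{\mathcal E}
\newcommand{\vK}{\mathcal K}
\newcommand{\vG}{\mathcal G}
\newcommand{\vM}{\mathcal M}
\newcommand{\h}{\mathfrak h}
\newcommand{\hb}{\bar{\mathfrak h}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[An $N$-body Levinson theorem]{Levinson's theorem for $N$-body potentials with critical decay}
\author{Claude}
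\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P25, 47A40, 81U10}
\keywords{$N$-body Schr\"odinger operators, threshold resonances, spectral shift function, Levinson's theorem, Efimov effect}

\begin{abstract}
We compute, at the lowest threshold, the spectral shift function of $N$-body Schr\"odinger operators whose potentials have inverse-square tails. The number of particles, their statistics and the number of clusters at the threshold are arbitrary. Subsystems may have threshold eigenvalues and resonances, subject to one condition on the angular profiles of the resonances. The proof also gives the Efimov eigenvalue asymptotics for any number of clusters, and the low-temperature universality of the cluster coefficients of stable resonant systems.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Levinson's theorem expresses the spectral shift function $\xi$ at the bottom of the continuous spectrum through bound states and threshold resonances. Jia, Nicoleau and Wang \cite{JNW} compared a potential with tail $q(\theta)r^{-2}$ to a model having the same tail. The low-energy part of their theorem reads
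\begin{equation}\label{one}
\xi(0+)=\vN_-+\vN_0+\sum_{0<\nu\le1}\nu m_\nu .
\end{equation}
Here $\vN_-$ and $\vN_0$ count negative and zero eigenvalues, and $m_\nu$ counts resonant states decaying like $r^{1-n/2-\nu}$. See \cite{Ca} for manifolds with conical ends.

Such potentials matter largely because they appear as effective interactions in the $N$-body problem. There, a spectral shift function was introduced by Buslaev and Merkur'ev \cite{BM} for $N=3$ and by Vasy and Wang \cite{VW} for all $N$, and its high-energy behavior is known \cite{VW}. The threshold is harder: when it involves many clusters and some subsystems are resonant, no general resolvent expansion is available. Our aim is to prove the analogue of \eqref{one} in this situation.

\medskip
Let $X$ be a Euclidean space of dimension $n$. Let $\{X_a\}$ be a finite family of subspaces, closed under intersection and containing $X$ and $\{0\}$. We write $x=x_a+x^a\in X_a\oplus X^a$, and $b\le a$ if $X_b\supset X_a$. We call $a$ \emph{proper} if $X_a\ne\{0\}$. An $N$-body operator is
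\[
H=-\Delta+V,\qquad V(x)=\sum_{X^a\ne\{0\}}V_a(x^a),\qquad V_a(y)=\frac{q_a(y/|y|)+o(1)}{|y|^2}\quad(|y|\to\infty),
\]
where $V_a$ is real and bounded and $q_a$ is continuous.

Statistics are described by a finite group $G\subset O(X)$ and a character $\varsigma:G\to\{\pm1\}$. We assume that $G$ permutes the $X_a$, that the fixed space of each $g\in G$ is one of them, and that $V_{ga}(gy)=V_a(y)$. The operator acts in the space $\vH$ of \emph{equivariant} $L^2$ functions, $u(gx)=\varsigma(g)u(x)$. This covers all mixtures of bosons, fermions and distinguishable particles.

Let $G_a$ be the pointwise stabilizer of $X_a$. The subsystem $H^a=-\Delta+\sum_{b\le a}V_b$ is an operator of the same kind on $X^a$, with group $G_a$. For $X^a=\{0\}$ it is $0$ on $\mathbb C$. We fix a number $\Sigma$ such that
\begin{equation}\label{Sigma}
H^a\ge\Sigma\quad\text{for every proper }a .
\end{equation}
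By the HVZ theorem, the largest such number is $\inf\sigma_{\rm ess}(H)$.

The \emph{order} of an equivariant solution of $Hu=\Sigma u$ is
\[
\nu(u)=\sup\{\alpha:\ \w x^{\alpha-1}u\in L^2\}.
\]
Put $\vN=\{\nu(u)>0\}$ and $\vE=\{\nu(u)\ge1\}$. Let $\vN_-$ be the number of eigenvalues below $\Sigma$, let $\vN_0$ be the multiplicity of $\Sigma$ as an eigenvalue, and set
\[
m_\nu=\dim\big(\{\nu(u)\ge\nu\}/\{\nu(u)>\nu\}\big)\quad(0<\nu<1),\qquad m_1=\dim\vE-\vN_0 .
\]

The role of $-\Delta_{\mathbb S^{n-1}}+q+(n-2)^2/4$ is played by a self-adjoint operator $L$ with discrete spectrum, which we build from the subsystems by induction. Let $n_\nu=\dim\ker(L-\nu^2)$. Viewed from far away, the solutions of order $\nu<1$ accumulate on $m_\nu$-dimensional subspaces of $\ker(L-\nu^2)$. We say that $H$ has \emph{fixed profiles} if only one subspace occurs for each $\nu\in(0,1)$ (Definition \ref{profile}). The induction requires:
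\begin{equation}\tag{R}
\text{every proper subsystem of $H$ has fixed profiles.}
\end{equation}
Nothing is asked of threshold eigenvalues, nor of the logarithmic cases $\nu=0$ and $\nu=1$. A subsystem can violate the condition only if $0<m_\nu<n_\nu$ for some $\nu<1$, that is, only if a degenerate level is partly resonant. Further cases where (R) holds are given in Corollary \ref{cor} and Proposition \ref{crit}.

\medskip
We next define $\xi$. Let $H_j$ be finitely many $N$-body operators with the same subspaces $X_a$. Their groups $G_j$ are subgroups of $G$, their characters are restrictions of $\varsigma$, and
\[
V_{j,a}(y)-V_{j',a}(y)=O(\w y^{-\rho_0}),\qquad\rho_0>\max\{n,2\}.
\]
Two of them \emph{agree at} $a$ if $G_{j,a}=G_{j',a}$ and $V_{j,b}=V_{j',b}$ for all $b\le a$. Given real weights $\epsilon_j$, the family is \emph{balanced} if, for each proper $a$, the sum of $\epsilon_j/|G_j|$ over each class of operators agreeing at $a$ is zero. We set
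\begin{equation}\label{ssf}
\w{\xi',f}=\lim_{\Lambda\to\infty}\sum_j\epsilon_j\Tr\big(1_{|x|<\Lambda}f(H_j)\big),\qquad f\in C_0^\infty(\R),
\end{equation}
with $\xi=0$ near $-\infty$. For a pair of one-body operators with weights $\pm1$, this is Krein's function.

The main example is the \emph{cluster family} of $N$ particles in $\R^d$, with the center of mass removed. Choose reference pair potentials with the same symmetries as the true ones, differing from them by $O(\w y^{-\rho_0})$. For a partition $\pi$ of the particles, $H_\pi$ has the true potentials inside the blocks, the reference potentials between blocks, and the group $G_\pi$. Its weight is
\[
\epsilon_\pi=c_\pi|G_\pi|/|G|,\qquad c_\pi=(-1)^{\#\pi-1}(\#\pi-1)!\,.
\]
One has $\sum_{\pi\ge b}c_\pi=0$ for proper $b$. By M\"obius inversion, $\sum_{\pi\wedge a=b}c_\pi=0$ for proper $a$, so the family is balanced. With zero reference potentials, \eqref{ssf} is the connected trace, as in \cite{BM,VW}. For $f(\lambda)=e^{-\tau\lambda}$ it is, up to a constant factor, the $N$-th cluster coefficient of the gas at inverse temperature $\tau$.

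\begin{theorem}\label{main}
Let $(H_j,\epsilon_j)$ be a balanced family. Assume that each $H_j$ satisfies \eqref{Sigma} and {\rm(R)}, and that $\vN_-(H_j)<\infty$. Then \eqref{ssf} defines a distribution, each $L_j$ is nonnegative, the limit
\begin{equation}\label{beta}
\beta=\lim_{s\downarrow0}\frac1{2s}\sum_j\epsilon_j\Tr e^{-s\sqrt{L_j}}
\end{equation}
exists, and
\begin{equation}\label{lev}
\xi(\Sigma+0)=\sum_j\epsilon_j\Big(\vN_-(H_j)+\vN_0(H_j)+\sum_{0<\nu\le1}\nu\,m_\nu(H_j)\Big)+\beta .
\end{equation}
This means that $\lambda\mapsto\xi(\Sigma+E\lambda)$ converges in $\mathcal D'(0,\infty)$ to the right side as $E\downarrow0$.
\end{theorem}

The term $\beta$ is absent from \eqref{one}, where both operators have the same $L$. It depends only on the tails and on the proper subsystems. The next theorem, on which the first rests, says that $H$ behaves at $\Sigma$ like a one-body operator with critical decay. Let $\lambda_k$ be the eigenvalues of $L$. If $L\ge0$, let $(\mu_k)$ be the list $(\sqrt{\lambda_k})$ in which, for each $\nu\in(0,1)$, we replace $m_\nu$ copies of $\nu$ by $-\nu$.

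\begin{theorem}\label{structure}
Assume \eqref{Sigma} and {\rm(R)}.

{\rm(a)} The space $\vN$ is finite-dimensional. Every finite positive order $\nu$ satisfies $\nu^2\in\sigma(L)$, and $m_\nu\le n_\nu$.

{\rm(b)} As $E\downarrow0$, the number of eigenvalues below $\Sigma-E$ is
\[
\frac{|\log E|}{2\pi}\sum_{\lambda_k<0}\sqrt{-\lambda_k}+o(|\log E|).
\]
If $L>0$, then $\vN_-<\infty$.

{\rm(c)} If $H\ge\Sigma$, the eigenvalues of $\omega^{-1}(H-\Sigma+\omega^2|x|^2)$ converge as $\omega\downarrow0$. The finite limits are $0$, with multiplicity $\vN_0+m_1$, and the numbers $2(2l+1+\mu_k)$, $l=0,1,\dots$
\end{theorem}

For rapidly decaying forces we obtain statements which do not mention (R).

\begin{cor}\label{cor}
Consider the cluster family of $N$ particles in $\R^d$, $d\ge2$, with pair potentials $O(\w y^{-\rho_0})$, $\rho_0>d(N-1)$, and zero reference potentials. Let $\Sigma=\inf\sigma_{\rm ess}(H)$ and assume $\vN_-<\infty$. The multiplicities below refer to the full Hamiltonian $H$.

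{\rm(a)} If $d\neq3$ and the particles are distinguishable, then, with no assumption on the subsystems,
\[
\xi(\Sigma+0)=\vN_-+\vN_0+m_1 .
\]

{\rm(b)} Let $d=3$ and $\Sigma=0$, with any statistics. Pairs may have zero resonances but no zero eigenvalue, and clusters of $3,\dots,N-1$ particles have $\vN=\{0\}$. Then
\[
\xi(0+)=\vN_-+\vN_0+\sum_{0<\nu\le1}\nu m_\nu+\beta ,
\]
where $\beta$ depends only on the masses, the statistics and the list of resonant pairs. If also $H\ge0$ and $\vN=\{0\}$, the connected trace of $e^{-\tau H}$ tends to $\beta$ as $\tau\to\infty$.
\end{cor}

Let us compare with earlier work. Two-cluster thresholds are analyzed in depth by Skibsted and Wang \cite{SW}. Asymptotics as in Theorem \ref{structure}(b) are due to Kirsch and Simon \cite{KS} for one particle. For three short-range particles they are due to Sobolev \cite{So} and Tamura \cite{Ta}, after Yafaev's proof of the Efimov effect \cite{Ya}. Three-cluster thresholds are considered in \cite{Wa}; see also the comment \cite{Gr1}. For more clusters, the results we know decide finiteness or infiniteness of the discrete spectrum in particular situations \cite{Gr2,BBV,RS}.

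For zero-range models, the ladders in Theorem \ref{structure}(c) are familiar in physics \cite{WC}. So is the computation of cluster coefficients from such ladders with a harmonic regulator \cite{CGO,LHD,EC}, which is the origin of \eqref{beta}. We borrow this device and justify it for true potentials.

Our results have two limitations. The limit in \eqref{lev} is a weak one, whereas \cite{JNW} also bounds $\xi'$ pointwise. Moreover, we do not know whether (R) always holds for rapidly decaying potentials when $d=1$ or $3$ and $N\ge4$.

The proof uses no resolvent expansion. We show by induction that the rescaled quadratic forms converge to a scale-invariant form, on a space with one channel for each threshold state of each subsystem. The convergence is of Mosco type with varying Hilbert spaces, as in \cite{KuS}. A uniform bound on $x\cdot\nabla$ lets us separate variables in the limit, which produces $L$. The origin is then treated with three-annulus and weighted estimates, in the manner of \cite{Si,LM}.

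Section 2 reduces $\xi(\Sigma+0)$ to the spectrum in a weak trap. Section 3 constructs $L$. Section 4 studies the resonant states and completes the induction and the proof of Theorem \ref{structure}. Section 5 proves Theorem \ref{main} and Corollary \ref{cor}.

\medskip\noindent{\bf Notation.}
Let $P=H-\Sigma$ and $P_R=-\Delta+R^2(V(Rx)-\Sigma)$, which is unitarily equivalent to $R^2P$. Their forms are $p$ and $p_R$, and $|p|$, $|p|_R$ are the forms of $|P|$, $|P_R|$. We write $p[u]=p(u,u)$. The \emph{rescaling} of $u$ at scale $R$ is $u_R(x)=R^{n/2-1}u(Rx)$, so that $p_R[u_R]=p[u]$. A superscript $a$ refers to $H^a$. We put
\[
\kappa_a=\dim X_a,\qquad\delta_a(x)=\min_{b\not\le a}|x^b|,\qquad B_r=\{|x|<r\}.
\]
Functions are equivariant and cut-offs are invariant unless we say otherwise. Constants never depend on $R$.

\section{A representation formula}

For a real Lipschitz function $f$ and any $u\in H^1(X)$, with or without symmetry, the IMS formula gives
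\begin{equation}\label{ims}
p_R[fu]=\re p_R(u,f^2u)+\||\nabla f|u\|^2 .
\end{equation}
If $a$ is proper and $u$ is $G_a$-equivariant, then
\begin{equation}\label{basic}
p_R[u]\ge\|\nabla_au\|^2+p^a_R[u]-C\|u/\delta_a\|^2,\qquad p_R^a[u]\ge0,
\end{equation}
where $p^a_R[u]$ is integrated over $x_a$.

A \emph{chart} of index $a$ is an open $G_a$-invariant cone $\Gamma$ such that $\delta_a\ge c|x|$ on $\Gamma$ and $g\Gamma\cap\Gamma=\emptyset$ for $g\notin G_a$. Each $x\ne0$ lies in a chart, with $X_a$ the smallest subspace containing $x$. Up to a normalizing constant, equivariant functions on $G\Gamma$ are the same as $G_a$-equivariant functions on $\Gamma$. A homogeneous partition of unity and \eqref{basic} give
\begin{equation}\label{hardy0}
p[u]\ge-C\|\w x^{-1}u\|^2 .
\end{equation}
By Agmon's argument, eigenfunctions below $\Sigma$ therefore decay exponentially.

Suppose that $P_-=(|P|-P)/2$ has finite rank. Then, for $R\ge R_0$,
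\begin{equation}\label{neg}
\|1_{|x|>r}P_{R,-}\|\le CR^2e^{-cRr},\qquad\big\||x-y|^2e^{|x-y|}P_{R,-}(x,y)\big\|_{L^2(X\times X)}\le C .
\end{equation}
The second bound controls the localization error of the nonlocal part of $|P_R|$. Hence, for real Lipschitz $\theta$,
\begin{equation}\label{ims2}
|p|_R[u\cos\theta]+|p|_R[u\sin\theta]\le|p|_R[u]+C\|\nabla\theta\|_\infty^2\|u\|^2 .
\end{equation}

Put $T=|P_R|+\omega^2|x|^2$ for $R\ge R_0$ and $0\le\omega\le1$. In the rest of this section we assume that each member of a balanced family has the following three properties. They are verified in Section 5.
\begin{itemize}
\item[(F)] $P_-$ has finite rank.
\item[(W)] Suppose that an invariant set is covered by $m$ balls of radius $\lambda^{-1/2}$. Then a space of functions supported in it, on which $p[u]\le\lambda\|u\|^2$, has dimension at most $Cm$. By scaling, the same holds for $p_R$.
\item[(T)] For $0<\omega\le1$, the limit $\Theta(\omega)=\lim_{R\to\infty}\Tr e^{-T}$ exists.
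\end{itemize}

\begin{theorem}\label{rep}
Under these assumptions, \eqref{ssf} defines a distribution, the limit $J_0=\lim_{\omega\downarrow0}\sum_j\epsilon_j\Theta_j(\omega)$ exists, and
\begin{gather}
\xi(\Sigma+0)=\sum_j\epsilon_j\vN_-(H_j)+J_0,\label{rep1}\\
\lim_{\tau\to\infty}\lim_{\Lambda\to\infty}\sum_j\epsilon_j\Tr\big(1_{B_\Lambda}e^{-\tau|H_j-\Sigma|}\big)=J_0 .\label{rep2}
\end{gather}
\end{theorem}

We need two lemmas.

\begin{lemma}\label{heat}
The following bounds are uniform in $R$, and the first two are uniform in $\omega$.

{\rm(a)} For invariant sets $A,A'$ and $0\le s\le1$, one has $\|1_{A'}e^{-sT}1_A\|\le Ce^{-\dist(A,A')}$. This remains true if a real invariant potential bounded by $1$ is added to $T$.

{\rm(b)} If $A$ is invariant and covered by $m$ unit balls, the $k$-th singular value of $e^{-T/2}1_A$ is at most $C_m\exp(-c_mk^{2/(3n)})$.

{\rm(c)} For $\omega>0$ and $\lambda\ge1$, $T$ has at most $C_\omega\lambda^n$ eigenvalues below $\lambda$.
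\end{lemma}

\begin{proof}
(a) Let $\phi$ be bounded and invariant, with $|\nabla\phi|\le1$. The real part of $e^\phi Te^{-\phi}$ is $T-|\nabla\phi|^2$ plus the operator with kernel $2(\cosh(\phi(x)-\phi(y))-1)P_{R,-}(x,y)$. By \eqref{neg} it is bounded below by $-C$. Thus $\|e^\phi e^{-sT}e^{-\phi}\|\le e^{Cs}$, and we take $\phi=\min\{\dist(\cdot,A),\dist(A,A')\}$.

(b) Let $0<\sigma\le1/2$. Suppose that $v=e^{-T/2}f$ satisfies $\|v\|\ge\sigma\|f\|$ on a $k$-dimensional space of functions $f$ supported in $A$. With $\lambda=2\log(1/\sigma)$, the spectral theorem gives
\[
\w{Tv,v}\le\lambda\|v\|^2+\lambda e^{-\lambda}\|f\|^2\le2\lambda\|v\|^2 .
\]
By (a), there is a cut-off $\chi$, supported within distance $C\lambda$ of $A$, with $\|\chi v\|\ge\|v\|/2$. By \eqref{ims2}, $p_R[\chi v]\le C\lambda\|\chi v\|^2$. Now (W) gives $k\le C_m\lambda^{3n/2}$.

(c) On the spectral subspace, a cut-off at radius $2\sqrt\lambda/\omega$ keeps at least half of the norm. Apply \eqref{ims2} and (W).
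\end{proof}

For $\re z\ge1$, the singular values of $1_Ae^{-zT}1_A$ obey the bound in (b). If two operators $S,S'$ obey that bound, we may estimate each singular value of $S-S'$ both by it and by $\|S-S'\|$. This gives
\begin{equation}\label{interp}
|\Tr S-\Tr S'|\le C_\vartheta\|S-S'\|^\vartheta,\qquad0<\vartheta<1 .
\end{equation}

Fix a chart $\Gamma$ of index $a$ for the large group $G$, and a $G_a$-invariant cone $\Gamma'$ whose closure lies in $\Gamma\cup\{0\}$. A \emph{cell at distance $r$} is a $G_a$-invariant set $A\subset\Gamma'\cap\{r\le|x|\le r+2\}$ covered by $|G|$ unit balls. Let $S_j(A)$ be $1_{G_jA}e^{-zT_j}1_{G_jA}$, regarded as an operator on the $G_{j,a}$-equivariant functions on $A$.

\begin{lemma}\label{compare}
If $H_j$ and $H_{j'}$ agree at $a$, if $1\le\re z\le3$ and if $r$ is large, then
\[
\|S_j(A)-S_{j'}(A)\|\le C|z|^{2\rho_0}r^{-\rho_0}.
\]
\end{lemma}

\begin{proof}
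Let $O\subset\Gamma$ be the $3cr$-neighborhood of $A$, with $c$ small. On $O$, the difference of the two rescaled potentials is at most $CR^{2-\rho_0}r^{-\rho_0}\le Cr^{-\rho_0}$. Let $W$ be this difference, extended invariantly to $G_{j'}O$ and by zero elsewhere, and put $T'=T_{j'}+W$. Duhamel's formula gives $\|e^{-zT'}-e^{-zT_{j'}}\|\le C|z|r^{-\rho_0}$.

Let $f$ be a unit vector supported in $A$, extended equivariantly for each of the two groups. Let $y(s)=e^{-sT_j}f-e^{-sT'}f$ on $O$. The local parts of $T_j$ and $T'$ coincide there. By \eqref{neg},
\[
\|(\partial_s+P_{j,R}+\omega^2|x|^2)y\|_{L^2(O)}\le Ce^{-c'r}.
\]
Take a $G_a$-invariant cut-off $\zeta$ with bounded gradient, supported in $O$ and equal to $1$ within distance $cr$ of $A$. By \eqref{ims}, \eqref{basic} and Lemma \ref{heat}(a),
\[
\frac d{ds}\|\zeta y\|^2\le C\|\zeta y\|^2+2\||\nabla\zeta|y\|^2+Ce^{-2c'r}\le C\|\zeta y\|^2+Ce^{-2c''r},\qquad0<s\le1 .
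\]
Since $y(0)=0$, the function $\Phi(z)=e^{-z}1_A(e^{-zT_j}-e^{-zT'})1_A$ is $O(e^{-c''r})$ on $[\frac12,1]$. It is holomorphic and bounded by $2$ in $\re z>0$. The harmonic measure of the slit $[\frac12,1]$ in this half-plane is at least $c|z|^{-2}$ for $\re z\ge1$, by comparison with the Green function with pole $\frac34$. The two-constants theorem gives $\|\Phi(z)\|\le Ce^{-cr/|z|^2}\le C(|z|^2/r)^{\rho_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rep}]
Cover $X\setminus\{0\}$ by finitely many cones $\Gamma'$ and their images under $G$. Split a large shell $\{\Lambda\le|x|<\Lambda'\}$ into cells which are permuted by $G$, with $O(r^{n-1})$ cells at distance between $r$ and $r+1$. The $G_j$-orbit of a cell of index $a$ has $|G_j|/|G_{j,a}|$ members. So the contribution of the shell to $\sum_j\epsilon_j\Tr e^{-zT_j}$ is
\[
\sum_A\sum_j\frac{\epsilon_j}{|G_j|}\,|G_{j,a}|\,\Tr S_j(A).
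\]
The family is balanced. By Lemma \ref{compare} and \eqref{interp} with $\vartheta\rho_0>n$, this sum is $O(|z|^{2\rho_0}\Lambda^{n-\vartheta\rho_0})$. Therefore
\[
Z_{R,\omega}(z)=\lim_{\Lambda\to\infty}\sum_j\epsilon_j\Tr(1_{B_\Lambda}e^{-zT_j}),\qquad1\le\re z\le3,
\]
exists uniformly in $R$ and $\omega$, and is $O(|z|^{2\rho_0})$.

For fixed $\Lambda$, Duhamel's formula and Lemma \ref{heat}(a) give $\|(e^{-T}-e^{-|P_R|})1_{B_\Lambda}\|\le C_\Lambda\omega^2$. By \eqref{interp}, $Z_{R,\omega}(1)\to Z_{R,0}(1)$ as $\omega\to0$, uniformly in $R$. By (T), $Z_{R,\omega}(1)\to\sum_j\epsilon_j\Theta_j(\omega)$ as $R\to\infty$. Hence both iterated limits exist and are equal. So $J_0$ exists and $Z_{R,0}(1)\to J_0$, which is \eqref{rep2}.

For real $z$ we have $Z_{R,0}(z)=Z_{R\sqrt z,0}(1)$. By Vitali's theorem, $Z_{R,0}(z)\to J_0$ on the line $\re z=2$. Any $f\in C_0^\infty(\R)$ can be written $f(\lambda)=\int\phi(\tau)e^{-(2+i\tau)\lambda}d\tau$ with $\phi$ a Schwartz function. The operator $f(P_R)-f(|P_R|)$ has finite rank and vanishes for large $R$. Taking $R=R_0$, we see that \eqref{ssf} defines a distribution. Letting $R\to\infty$, dominated convergence gives
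\[
\w{\xi',f(R^2(\cdot-\Sigma))}\to J_0f(0).
\]
Since $\xi=\sum_j\epsilon_j\vN_-(H_j)$ just below $\Sigma$, this proves \eqref{rep1}.
\end{proof}

\section{The effective operator at the threshold}

We now consider a single operator satisfying \eqref{Sigma} and (R), and argue by induction on $\dim X$.

\subsection{Channels and convergence of forms}
Let $\vE_a$ be the space $\vE$ of $H^a$. For proper $a$, the induction provides an inner product on this finite-dimensional space and, for large $R$, isometries $\iota_{a,R}:\vE_a\to\vH^a$. They commute with the action of $G$, their ranges consist of functions supported in a fixed ball, and
\begin{equation}\label{iota}
\|1_{|y|>\delta}\,\iota_{a,R}e\|\to0\quad(\delta>0),\qquad p_R^a[\iota_{a,R}e]\to0\qquad\text{as }R\to\infty .
\end{equation}

Let $\vK^\circ$ be the equivariant part of $\bigoplus_{a\text{ proper}}L^2(X_a;\vE_a)$, and put
\[
J_R\varphi=\sum_a(1\otimes\iota_{a,R})\varphi_a .
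\]
Once $\iota_R$ has been defined for $H$ itself, we add the summand $\vE$, regarded as supported at the origin, and write $\vK=\vK^\circ\oplus\vE$. A function on $X$ acts on each summand by restriction to $X_a$.

The sets $X_a\cap\{\delta_a>0\}$ are disjoint and have full measure in $X_a$. So \eqref{iota} implies
\[
\|J_R\varphi\|\to\|\varphi\|,\qquad\|fJ_R\varphi-J_Rf\varphi\|\to0
\]
for bounded continuous $f$. This holds also without equivariance. Given $R_i\to\infty$, we write $u_i\to\varphi$ if $\|u_i-J_{R_i}\varphi\|\to0$. Local convergence means convergence after multiplication by cut-offs.

\begin{definition}
Let $\Omega\subset X$ be open and invariant. A sequence $(u_i)$ is \emph{bounded} if its supports lie in one compact subset of $\Omega$, and $\|u_i\|$ and $p_{R_i}[u_i]$ are bounded. We say that $p_{R_i}$ \emph{converges on $\Omega$} to a Hermitian form $\h$ with domain $Q$ if the following hold, also along subsequences.
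\begin{itemize}
\item[(C1)] Every bounded sequence has a subsequence converging to an element of $Q$.
\item[(C2)] If $u_i\to\varphi$ is bounded, then $\h[\varphi]\le\liminf p_{R_i}[u_i]$.
\item[(C3)] Each $\varphi\in Q$ has a \emph{recovery sequence}: a bounded sequence $u_i\to\varphi$ with $p_{R_i}[u_i]\to\h[\varphi]$.
\end{itemize}
We say that $p_R$ converges if this holds for all sequences $R_i\to\infty$. When $\Omega=X$ and the limit is a closed form, $Q$ means the part of its domain with bounded support.
\end{definition}

Given (C1), conditions (C2) and (C3) together are equivalent to the existence, for each $\varphi\in Q$, of a bounded sequence $u_i\to\varphi$ such that
\begin{equation}\label{C4}
p_{R_i}(u_i,v_i)\to\h(\varphi,\psi)\quad\text{for every bounded }v_i\to\psi .
\end{equation}
Indeed, any recovery sequence satisfies \eqref{C4}: apply (C2) to $u_i+sv_i$ and let $s\to0$ in $\mathbb C$. Conversely, \eqref{C4} gives (C2) because $p_{R_i}[v_i-u_i]\ge-C\|v_i-u_i\|^2$. This lower bound holds on compact subsets of $X\setminus\{0\}$ by \eqref{hardy0}, and everywhere if $P\ge0$.

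If $f$ vanishes near the support of $\varphi$, then \eqref{ims} and \eqref{C4} give $p_{R_i}[fu_i]\to0$. Hence a recovery sequence can be cut off to any neighborhood of that support.

A form is \emph{scale invariant} if it is preserved by the maps $\varphi_a(x_a)\mapsto s^{\kappa_a/2-1}\varphi_a(sx_a)$, $s>0$. Besides \eqref{iota}, the induction hypothesis is the following.

\medskip\noindent
(I) \emph{For each proper $a$, $p^a_R$ converges on $X^a$ to a closed, nonnegative, scale-invariant form $\hb^a$ on $\vK^a$, which vanishes on $\vE_a$. Sets of bounded form norm with supports in a fixed ball are precompact in $\vK^a$.}
\medskip

If $X^a=\{0\}$, then $\vE_a=\mathbb C$ for $\Sigma=0$ and $\vE_a=\{0\}$ for $\Sigma<0$. In both cases \eqref{iota} and (I) are trivial.

For $u$ supported in a compact set $K\subset X\setminus\{0\}$, put $\|u\|_R^2=p_R[u]+C_K\|u\|^2$, with $C_K$ so large that $\|u\|_R\ge\|u\|$. By the IMS formula, multiplication by an invariant Lipschitz function is bounded for this norm, uniformly in $R$.

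\begin{prop}\label{outer}
The forms $p_R$ converge on $X\setminus\{0\}$ to a scale-invariant form $\h$. Its domain $Q$ is dense in $\vK^\circ$ and stable under invariant Lipschitz multipliers. The elements of $Q$ supported in a given compact set form a Hilbert space for the form norm, compactly embedded in $\vK^\circ$.
\end{prop}

\begin{proof}
In a chart of index $a$, only the channels $b\le a$ occur, and together they form $L^2(X_a;\vK^a)$. There $P_R=P_R^a-\Delta_a+I_{a,R}$, and $I_{a,R}$ converges locally uniformly to a continuous function $I_a$, homogeneous of degree $-2$. We claim that the limit in the chart is
\begin{equation}\label{local}
\int_{X_a}\big(\|\nabla_a\varphi(x_a)\|^2+\hb^a[\varphi(x_a)]\big)\,dx_a+\w{I_a\varphi,\varphi}.
\end{equation}
The last term passes to the limit along any convergent sequence. For the others, expand in a Fourier series in $x_a$ on a large cube. The form becomes
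\[
\sum_\eta\big(|\eta|^2\|u_\eta\|^2+p^a_R[u_\eta]\big).
\]
For a bounded sequence, the frequencies $|\eta|>\Lambda$ have total norm $O(\Lambda^{-1})$. Applying (I) to each coefficient gives (C1), and Fatou's lemma gives (C2). For (C3), recover finitely many coefficients, pass to a diagonal sequence, and cut off near the support of $\varphi$. The same expansion shows completeness and compactness for \eqref{local}. This form is clearly scale invariant.

Now take a finite homogeneous partition $1=\sum f_l$ with $f_l$ supported in $G\Gamma_l$, where the $\Gamma_l$ are charts. Take homogeneous cut-offs $\theta_l$, supported in $G\Gamma_l$ and equal to $1$ near the support of $f_l$. Let $(\h_l,Q_l)$ be the limit in $\Gamma_l$, and set
\[
Q=\{\varphi:\ f_l\varphi\in Q_l\text{ for all }l\},\qquad\h(\varphi,\psi)=\sum_l\h_l(f_l\varphi,\theta_l\psi).
\]
Then $Q$ is exactly the set of limits of bounded sequences, so $\theta_l\psi\in Q_l$ and (C1) holds. The sum of recovery sequences for the $f_l\varphi$ satisfies \eqref{C4}. It follows that $\h$ is Hermitian, is independent of the choices, and is the limit. By (C2) and (C3), multipliers are bounded for the form norm. So completeness and compactness follow from the local statements. Finally, $Q$ contains the equivariant elements with $\varphi_a\in C_0^\infty(X_a\cap\{\delta_a>0\};\vE_a)$, and these are dense.
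\end{proof}

\subsection{Separation of variables}
Let $S_a$ be the unit sphere of $X_a$, and let $\vG$ be the equivariant part of $\bigoplus_{a\text{ proper}}L^2(S_a;\vE_a)$. With $t=\log|x|$, we identify $\varphi\in\vK^\circ$ with the $\vG$-valued function
\[
w(t)=\big(e^{(\kappa_a/2-1)t}\varphi_a(e^t\,\cdot)\big)_a,\qquad\|\varphi\|^2=\int e^{2t}\|w(t)\|^2dt .
\]
Rescaling becomes translation in $t$. Bounded sequences need not have bounded gradients, because of the resonances and bound states of subsystems. Their radial derivatives, however, are bounded.

\begin{lemma}\label{radial}
If $u$ is supported in a compact set $K\subset X\setminus\{0\}$, then $\|x\cdot\nabla u\|\le C_K\|u\|_R$. If $u_i\to w$ is bounded in $X\setminus\{0\}$, then $w\in H^1(\R;\vG)$. Moreover, for $v_i\to z$ and smooth $f=f(t)$,
\begin{equation}\label{comm}
\w{(2\nabla f\cdot\nabla+\Delta f)u_i,v_i}\to\int\w{2f'w'+f''w,z}\,dt .
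\end{equation}
\end{lemma}

\begin{proof}
Fix $x$, and list the subspaces $X_b$ by increasing distance $d_1\le d_2\le\cdots$ from $x$. Let $Y_l$ be the intersection of the first $l$ of them, with $Y_0=X$, and let $\Pi_l$ be the projection onto $Y_l$. Then $x=\sum_l(\Pi_{l-1}-\Pi_l)x$. The $l$-th term lies in $Y_{l-1}=X_a$. If it is nonzero, then $a$ is proper and its length is at most $\dist(x,Y_l)\le Cd_l\le C\delta_a(x)$. Hence
\[
|x\cdot\nabla u|\le C\sum_{a\text{ proper}}\delta_a|\nabla_au| .
\]
The function $\delta_au$ is $G_a$-equivariant. By \eqref{basic} and \eqref{ims},
\[
\sum_a\|\delta_a\nabla_au\|^2\le2\sum_ap_R[\delta_au]+C\|u\|^2\le2\re p_R\Big(u,\sum_a\delta_a^2u\Big)+C\|u\|^2 .
\]
Since $\sum_a\delta_a^2$ is invariant, the right side is at most $C\|u\|_R^2$.

Write $D=x\cdot\nabla+n/2=D_a+D^a$, where $D_a$ and $D^a$ are the antisymmetric dilation generators of $X_a$ and $X^a$. On the channel $a$, let $D$ act as $D_a$. Take $e\in\vE_a$, and $\phi\in C_0^\infty(X_a)$ supported near a point where $\delta_a>0$. Let $e_i$ be $\iota_{a,R_i}e$, cut off to a ball so small that $\phi\otimes e_i$ is supported in a chart of index $a$. By \eqref{iota} and \eqref{ims}, both $p^a_{R_i}[e_i]$ and $p^a_{R_i}[|y|^2e_i]$ tend to zero. We have
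\[
-4\w{\phi\otimes D^ae_i,u_i}=p^a_{R_i}(\phi\otimes|y|^2e_i,u_i)-p^a_{R_i}(\phi\otimes e_i,|x^a|^2u_i).
\]
After localizing $u_i$ to the chart, \eqref{basic} bounds $p^a_{R_i}[u_i]$ and $p^a_{R_i}[|x^a|^2u_i]$. By Cauchy--Schwarz, the right side tends to zero. Therefore, with $\varphi$ the limit of $u_i$,
\[
\w{Du_i,\phi\otimes e_i}\to-\w{\varphi_a,D_a\phi\otimes e}.
\]
These test elements span a dense set, and $Du_i$ is bounded in $L^2$. So $D\varphi\in\vK^\circ$, and $\w{Du_i,v_i}\to\w{D\varphi,\psi}$ whenever $v_i\to\psi$. Finally, $D-1$ acts on $w$ as $d/dt$, and $2\nabla f\cdot\nabla+\Delta f=|x|^{-2}(2f'(D-1)+f'')$. This gives \eqref{comm}.
\end{proof}

\begin{prop}\label{sep}
There is a self-adjoint operator $L$ on $\vG$, bounded below and with compact resolvent, such that
\[
\h[w]=\int\big(\|w'\|^2+\w{Lw,w}\big)\,dt .
\]
The domain $Q$ consists of all compactly supported $w$ for which the right side, taken in the form sense, is finite.
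\end{prop}

\begin{proof}
For smooth complex $f=f(t)$,
\[
p_R(fu,v)-p_R(u,\bar fv)=-\w{(2\nabla f\cdot\nabla+\Delta f)u,v}.
\]
Insert two recovery sequences and use \eqref{C4} and \eqref{comm}. We find that the translation-invariant form $\mathfrak b(w,z)=\h(w,z)-\int\w{w',z'}dt$ satisfies
\begin{equation}\label{module}
\mathfrak b(fw,z)=\mathfrak b(w,\bar fz).
\end{equation}

Choose a real $\eta\in C_0^\infty(\R)$ with $\sum_l\eta(t+2\pi l)^2=1$. On $2\pi$-periodic functions that are locally in $Q$, consider the form
\[
\h[\eta w]-\int\eta'^2\|w\|^2dt=\int_0^{2\pi}\|w'\|^2dt+\mathfrak b[\eta w].
\]
By Proposition \ref{outer}, it is densely defined, closed and bounded below in $L^2(\R/2\pi\mathbb Z;\vG)$, and its operator has compact resolvent. By \eqref{module}, it does not depend on $\eta$, so it is translation invariant. Thus each subspace $e^{imt}\vG$ reduces the operator. Let $L$ be its part for $m=0$. By \eqref{module}, its part in $e^{imt}\vG$ is $m^2+L$. This proves the assertion for $w$ supported in an interval shorter than $2\pi$. The general case follows by a partition of unity.
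\end{proof}

Let $(g_k)$ be an orthonormal eigenbasis of $L$, and write $w_k=\w{w,g_k}$.

\begin{lemma}\label{limit}
Let $u_i$ be locally in $H^1$ and bounded in $L^2_{\rm loc}$ on $\{\log|x|\in I\}$, where $I$ is an open interval. Suppose that $|p_{R_i}(u_i,v)|\le o(1)\|v\|_{R_i}$, uniformly for $v$ supported in any compact subset. Then $fu_i$ is a bounded sequence for each $f\in C_0^\infty(I)$. A subsequence converges locally to some $w$ with $w_k''=\lambda_kw_k$ on $I$.
\end{lemma}

\begin{proof}
By \eqref{ims}, $\|fu_i\|_{R_i}^2\le o(1)\|fu_i\|_{R_i}+C$ for real $f$. Apply (C1), and then \eqref{C4} with recovery sequences of test functions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}(b)]
Fix a large $\ell$. Take a partition $\sum f_l(t)^2=1$ by translates with step $\ell$, with supports of length $\ell'=\ell+\sqrt\ell$ and $\sum f_l'^2\le C/\ell$. Merge the pieces inside a large fixed ball, and those outside the radius $CE^{-1/2}$. By the IMS formula, the number of eigenvalues below $\Sigma-E$ is at most the sum, over the pieces, of the negative indices of
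\[
p[u]+E\|u\|^2-C\ell^{-1}\||x|^{-1}u\|^2 ,
\]
where the last term may be omitted near the origin. The inner piece contributes $O(1)$, and the outer piece contributes nothing by \eqref{hardy0}. There remain $|\log E|/(2\ell)+O(1)$ annuli. By (C1), (C2) and Proposition \ref{sep}, each distant annulus contributes at most
\[
\#\Big\{(k,m):\ m\ge1,\ \lambda_k+\frac{\pi^2m^2}{\ell'^2}\le\frac C\ell\Big\}=\frac\ell\pi\sum_{\lambda_k<0}\sqrt{-\lambda_k}+o(\ell).
\]
This number is zero if $L>0$ and $\ell$ is large.

For the lower bound, take the Dirichlet eigenfunctions of $-\partial_t^2+L$ on an interval of length $\ell-1$ that have negative eigenvalues. By (C3) and \eqref{C4}, every distant annulus of length $\ell$ in $t$ carries a space of the same dimension on which $p[u]\le-c_\ell\||x|^{-1}u\|^2$. Use disjoint annuli inside $\{|x|^2<c_\ell/E\}$. Then let $E\to0$ and $\ell\to\infty$.
\end{proof}

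In particular, the spectrum below $\Sigma$ is discrete, and $\vN_-<\infty$ implies $L\ge0$.

\section{Resonant states and the spectrum in a weak trap}

\subsection{Solutions at the threshold}
Put $\sigma_\infty=\{\sqrt{\lambda_k}:\lambda_k>0\}$, and
\[
\|u\|_{(t)}^2=\int_{t<\log|x|<t+1}|x|^{-2}|u|^2dx,\qquad\|w\|_{(t)}^2=\int_t^{t+1}\|w(s)\|^2ds .
\]
Then $\|u_R\|_{(t)}=\|u\|_{(t+\log R)}$, and these norms pass to local limits. The order $\nu(u)$ is the supremum of those $\alpha$ for which $e^{\alpha t}\|u\|_{(t)}$ stays bounded as $t\to\infty$. Solving $w_k''=\lambda_kw_k$ on $\R$, we see that
\begin{equation}\label{liou}
0<\alpha\notin\sigma_\infty\quad\text{and}\quad\sup_{t\in\R}e^{\alpha t}\|w\|_{(t)}<\infty\qquad\text{imply}\qquad w=0 .
\end{equation}

\begin{lemma}\label{three}
Let $0<\alpha\notin\sigma_\infty$. There are $t_\alpha$ and $C_\alpha$ such that, for every solution of $Pu=0$, the function $A(t)=e^{\alpha t}\|u\|_{(t)}$ satisfies
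\[
A(t)\le C_\alpha\max\{A(t_1),A(t_2)\},\qquad t_\alpha\le t_1\le t\le t_2 .
\]
\end{lemma}

\begin{proof}
Otherwise there are solutions and intervals $[t_1,t_2]$, with $t_1\to\infty$, on which $\max A=1$ while the endpoint values tend to zero. Rescale and normalize so that the maximum is at $t=0$. The endpoints then tend, along a subsequence, to some $\tau_1\in[-\infty,0]$ and $\tau_2\in[0,\infty]$. Lemma \ref{limit} gives a limit $w$ on $(\tau_1,\tau_2+1)$.

The mass on the unit interval next to a finite endpoint tends to zero. So no mass is lost there, and $\|w\|_{(0)}=1$. If an endpoint is finite, $w$ vanishes on an interval, hence identically. If both are infinite, $w=0$ by \eqref{liou}. Either case is a contradiction.
\end{proof}

If $0<\alpha<\nu(u)$ and $\alpha\notin\sigma_\infty$, letting $t_2\to\infty$ gives
\begin{equation}\label{decay}
\|u\|_{(t)}\le C_\alpha e^{-\alpha(t-s)}\|u\|_{(s)},\qquad t\ge s\ge t_\alpha .
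\end{equation}

Next, let $F$ be a finite-dimensional normed space of solutions whose nonzero elements all have the same order $\nu\in(0,\infty)$. Let $\nu<\alpha\notin\sigma_\infty$. For each unit vector of $F$, the function $A$ is unbounded. By compactness there is $t_*$ such that each unit vector has $A(s)>C_\alpha(1+A(t_\alpha))$ for some $s\in[t_\alpha,t_*]$. Lemma \ref{three} then forces $A(t)>1+A(t_\alpha)$ for all $t\ge t_*$. Applying it again, we get for all $u\in F$
\begin{equation}\label{growth}
\|u\|_F+e^{\alpha s}\|u\|_{(s)}\le Ce^{\alpha t}\|u\|_{(t)},\qquad t_\alpha\le s\le t,\quad t\ge t_* .
\end{equation}

\begin{lemma}\label{blow}
Let $R_i\to\infty$.

{\rm(a)} Let $v_i$ be rescalings at scale $R_i$ of elements of $F$, with $\|v_i\|_{(0)}=1$. A subsequence converges locally on $X\setminus\{0\}$ to $e^{-\nu t}g$, where $0\ne g\in\ker(L-\nu^2)$. If $\nu<1$, then $\lim_{\delta\to0}\limsup_i\|v_i\|_{L^2(B_\delta)}=0$.

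{\rm(b)} Let $v_i$ be rescalings at scale $R_i$ of elements of $\vE$, bounded in $L^2(B_1)$. Then $v_i\to0$ in $L^2_{\rm loc}(X\setminus\{0\})$.
\end{lemma}

\begin{proof}
(a) By \eqref{decay}, \eqref{growth} and Lemma \ref{limit}, there is a limit with $\|w\|_{(0)}=1$ and $\|w\|_{(t)}\le C_\varepsilon e^{-\nu t+\varepsilon|t|}$ for all $\varepsilon>0$. Only $e^{-\nu t}g$ has this behavior. If $\nu<1$, use \eqref{growth} with $\alpha<1$. It gives $\|v_i\|_{L^2(B_\delta)}\le C\delta^{1-\alpha}$ for $R_i^{-1}\le\delta\le1$.

(b) By \eqref{decay}, the sequence is locally bounded. Any limit is $O(e^{-\alpha t})$ at $+\infty$ for every $\alpha<1$. So its components are multiples of $e^{-\nu t}$ with $\nu\ge1$. Since $\int_{-\infty}^0e^{2t}\|w\|^2dt<\infty$, they all vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}(a)]
Lemma \ref{blow}(a) with $\dim F=1$ shows that finite positive orders lie in $\sigma_\infty$. Hence \eqref{decay} holds on all of $\vN$ with one small $\alpha$. The $L^2$ norm of $u\in\vN$ on any ball is thus controlled by its norm on one fixed ball. Elliptic regularity and Rellich's theorem give $\dim\vN<\infty$.

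Let $F_\nu$ be a complement of $\{\nu(u)>\nu\}$ in $\{\nu(u)\ge\nu\}$. Take bases of $F_\nu$ that are orthonormal for $\|\cdot\|_{(\log R_i)}$. Along a subsequence, their rescalings converge to orthonormal functions of the form $e^{-\nu t}g$. Thus $m_\nu\le\dim F_\nu\le n_\nu$.
\end{proof}

For $\nu<1$, the vectors $g$ just obtained span a space $\vM_\nu\subset\ker(L-\nu^2)$ of dimension $m_\nu$. We call it the \emph{profile} along that subsequence. By \eqref{decay} and \eqref{growth}, it does not depend on the choice of $F_\nu$.

\begin{definition}\label{profile}
$H$ has \emph{fixed profiles} if, for each $\nu\in(0,1)$, only one space $\vM_\nu$ arises in this way.
\end{definition}

In that case, a subsequence argument shows that each $e^{-\nu t}g$ with $g\in\vM_\nu$ is a limit of rescaled elements of $F_\nu$ along every sequence $R_i\to\infty$.

Fix a smooth $\chi=\chi(t)$, equal to $1$ for $t\le0$ and to $0$ for $t\ge1$. Give $\vE$ the inner product $\int\w x^{-2}u\bar v$, and define, for large $R$,
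\[
A_Re=\chi e_R,\qquad\iota_R=A_R(A_R^*A_R)^{-1/2}.
\]
By \eqref{ims}, $p_R[\chi e_R]=\||\nabla\chi|e_R\|^2$. So Lemma \ref{blow}(b) gives \eqref{iota} for $\iota_R$. The construction commutes with isometries between systems, as required in Section 3.

\subsection{The limit at the origin}
From now on, assume $\vN_-<\infty$. Fix $\alpha>0$ smaller than $1$ and than every element of $\sigma_\infty$, and put
\[
|u|_\alpha=\|u\|_{L^2(B_1)}+\sup_{t\ge0}e^{\alpha t}\|u\|_{(t)} .
\]
The next estimate replaces Hardy's inequality. It remains valid when $0\in\sigma(L)$.

\begin{lemma}\label{hardy}
If $u$ is supported in $B_R$, $R\ge1$, there is $v\in\vN$ with $|u-v|_\alpha\le CR^\alpha|p|[u]^{1/2}$.
\end{lemma}

\begin{proof}
Otherwise there are $u_i$ supported in $B_{R_i}$, and $z_i\in u_i+\vN$, such that
\[
|z_i|_\alpha=\dist(z_i,\vN)=1,\qquad\varepsilon_i=R_i^\alpha|p|[u_i]^{1/2}\to0 .
\]
Let $\phi$ have compact support in $\{\w x\ge r\}$, $r\ge1$. Then $p(z_i,\phi)=p(u_i,\phi)$, and this vanishes if $r>2R_i$. Hence
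\begin{equation}\label{small}
|p(z_i,\phi)|\le C\varepsilon_ir^{-\alpha}|p|[\phi]^{1/2}.
\end{equation}
A subsequence of $z_i$ therefore converges in $L^2_{\rm loc}(X)$ to a solution $z$ with $|z|_\alpha\le1$, so $z\in\vN$. Replace $z_i$ by $z_i-z$. Then $1\le|z_i|_\alpha\le2$ and $z_i\to0$ locally. So there are $t_i\to\infty$ with $e^{\alpha t_i}\|z_i\|_{(t_i)}\ge1/2$.

Rescale $e^{\alpha t_i}z_i$ at scale $e^{t_i}$. By \eqref{small} and \eqref{neg}, Lemma \ref{limit} applies. It gives a nonzero solution with $\|w\|_{(t)}\le2e^{-\alpha t}$ on $\R$, which contradicts \eqref{liou}.
\end{proof}

Fix $R_i\to\infty$ along which all profiles exist. Let $M$ be the operator equal to $-\nu$ on $\vM_\nu$, for $0<\nu<1$, and to $\sqrt L$ on the orthogonal complement of these spaces. Its eigenvalues are the numbers $\mu_k>-1$, and we choose the basis so that $Mg_k=\mu_kg_k$. On $\vK=\vK^\circ\oplus\vE$, define the closed form
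\begin{equation}\label{hbar}
\hb[w\oplus e]=\sum_k\int_\R|w_k'-\mu_kw_k|^2dt
\end{equation}
on its maximal domain.

\begin{theorem}\label{vertex}
The forms $|p|_{R_i}$ converge on $X$ to $\hb$.
\end{theorem}

\begin{proof}
Boundedness now refers to $|p|_{R_i}$. By \eqref{ims2}, a bounded sequence remains bounded after it is cut off away from the origin.

\emph{Step 1: a core.} Let $\mathcal C$ be spanned by $\vE$, by the functions $f(t)g_k$ with $f\in C_0^\infty(\R)$, and by the functions $\chi e^{\mu_kt}g_k$ with $\mu_k<0$. We claim that each element of the domain with bounded support is a limit, in form norm, of elements of $\mathcal C$ supported in a fixed ball.

It suffices to treat one component $e^{\mu t}y(t)$. Its form is $\int e^{2\mu t}|y'|^2$, and its squared norm is $\int e^{2(1+\mu)t}|y|^2$. Since $1+\mu>0$, the one-dimensional Hardy inequality shows that the form controls the norm on functions vanishing beyond a fixed $t$. So $y(\max\{t,-s\})$ converges to $y$ as $s\to\infty$. After smoothing, we may thus assume that $y$ is smooth, and constant near $-\infty$. This settles the case $\mu<0$. If $\mu\ge0$, cutting $y$ off over $[-2s,-s]$ costs $O(1/s)$.

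\emph{Step 2: recovery of the core.} For $\varphi=w\oplus e\in\mathcal C$ we find a bounded sequence $u_i\to\varphi$ such that, for every bounded $u_i'\to z\oplus e'$,
\begin{equation}\label{pair}
|p|_{R_i}(u_i,u_i')\to\sum_k\int(w_k'-\mu_kw_k)\overline{(z_k'-\mu_kz_k)}\,dt .
\end{equation}
The sum is finite and the integrands have compact support. For $f(t)g_k$, use Proposition \ref{sep}, \eqref{C4} and \eqref{neg}.

For $\chi e^{\mu t}g_k$ with $\mu=\mu_k<0$, take $u_i=\chi v_i$, where the $v_i$ are rescaled solutions converging to $e^{\mu t}g_k$. By Lemma \ref{blow}(a), no mass is lost at the origin. The function
\[
P_{R_i}u_i=-(2\nabla\chi\cdot\nabla+\Delta\chi)v_i
\]
is bounded in $L^2$, by Lemmas \ref{limit} and \ref{radial}. By \eqref{comm},
\[
p_{R_i}(u_i,u_i')\to-\int(2\mu\chi'+\chi'')e^{\mu t}\,\overline{z_k}\,dt=\int\chi'e^{\mu t}\,\overline{(z_k'-\mu z_k)}\,dt .
\]
By Green's formula, elements of $\vN$ are orthogonal to the eigenfunctions below $\Sigma$. Since these decay exponentially, $\|P_{R_i,-}u_i\|\to0$, and \eqref{pair} follows. For $e\in\vE$, the same argument applies to $u_i=\iota_{R_i}e$, and the limit is zero by Lemma \ref{blow}(b).

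In particular, $|p|_{R_i}[u_i]\to\hb[\varphi]$. Step 1 and a diagonal argument now give (C3).

\emph{Step 3: compactness.} Let $(u_i)$ be any bounded sequence. After rescaling, Lemma \ref{hardy} gives rescaled elements $v_i$ of $\vN$ with
\[
\|u_i-v_i\|_{(t)}\le Ce^{-\alpha t}\quad(t\ge-\log R_i),\qquad\|u_i-v_i\|_{L^2(B_\delta)}\le C\delta^{1-\alpha}\quad(\delta\ge1/R_i).
\]
So $v_i$ is bounded in $L^2(B_1)$. Decompose it along $\vN=\vE\oplus\bigoplus_{\nu<1}F_\nu$. By Lemma \ref{blow}, normalized components have linearly independent limits on $B_1$. Hence each component is bounded. Along a subsequence, $\chi v_i$ then converges to an element
\[
\Big(\sum_{\mu_k<0}c_k\chi e^{\mu_kt}g_k\Big)\oplus e .
\]
The remainder $u_i-\chi v_i$ has uniformly small mass near the origin. It converges elsewhere, along a further subsequence, by Proposition \ref{outer}. Thus $u_i\to\psi=z\oplus e$, and
\begin{equation}\label{bc}
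\|z_k\|_{(t)}\le Ce^{-\alpha t}\quad\text{as }t\to-\infty,\quad\text{whenever }\mu_k\ge0 .
\end{equation}

\emph{Step 4: the lower bound.} Let $\gamma=\liminf|p|_{R_i}[u_i]$. By Cauchy--Schwarz, the right side of \eqref{pair} has modulus at most $(\gamma\,\hb[\varphi])^{1/2}$ for all $\varphi\in\mathcal C$. Taking $\varphi=f(t)g_k$, the Riesz theorem gives
\[
z_k'-\mu_kz_k=F_0+ce^{-\mu_kt},\qquad F_0\in L^2(\R).
\]
If $\mu_k\le0$, then $c=0$ because $z_k$ vanishes for large $t$. If $\mu_k>0$, integration gives $z_k=-ce^{-\mu_kt}/(2\mu_k)+O(1)$ as $t\to-\infty$. Then $c=0$ by \eqref{bc}, since $\alpha<\mu_k$.

Every finite sum $\psi'$ of components of $\psi$ therefore lies in the domain of $\hb$. Letting $\varphi\to\psi'$ as in Step 1, we obtain $\hb[\psi']\le\gamma$. Hence $\hb[\psi]\le\gamma$. This proves (C1) and (C2).
\end{proof}

With $r=e^t$ and $w_k=r^{\mu_k}y(r)$, the $k$-th component of $\hb+\omega^2|x|^2$ is
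\[
\int_0^\infty\big(|y'|^2+\omega^2r^2|y|^2\big)r^{1+2\mu_k}dr\quad\text{in }L^2(r^{1+2\mu_k}dr).
\]
For $\omega>0$, the Laguerre functions $e^{-\omega r^2/2}L_l^{(\mu_k)}(\omega r^2)$ form an eigenbasis. So the spectrum is discrete and consists of
\begin{equation}\label{ladder}
0\ \text{ with multiplicity }\dim\vE,\qquad2\omega(2l+1+\mu_k),\quad l\ge0 .
\end{equation}
This gives the precompactness required in (I). Hence, if $H\ge\Sigma$ and $H$ has fixed profiles, Theorem \ref{vertex} is statement (I) for $H$. The induction is complete.

\begin{cor}\label{trap}
Assume {\rm(R)} and $\vN_-<\infty$. For $\omega>0$, the eigenvalues of $|P_R|+\omega^2|x|^2$ converge to \eqref{ladder} as $R\to\infty$, with multiplicity. If that list is finite, the remaining eigenvalues tend to $+\infty$.
\end{cor}

\begin{proof}
Any sequence has a subsequence along which the profiles exist, and \eqref{ladder} does not depend on them. Elements of bounded support form a core for $\hb+\omega^2|x|^2$. So (C3) and the min-max principle give the upper bounds.

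For the lower bounds, consider a spectral subspace of bounded energy and cut it off at radius $\Lambda$. By \eqref{ims2}, this raises the Rayleigh quotient by $O(\Lambda^{-2})$. Apply (C1) and (C2), and let $\Lambda\to\infty$.
\end{proof}

Since $R^2(P+R^{-4}|x|^2)$ is unitarily equivalent to $P_R+|x|^2$, this also proves Theorem \ref{structure}(c).

\section{Proof of Levinson's theorem}

We first verify the assumptions of Section 2. Property (F) follows from $\vN_-<\infty$.

\begin{lemma}
If {\rm(R)} holds and $\vN_-<\infty$, then {\rm(W)} holds.
\end{lemma}

\begin{proof}
Put $\rho=\lambda^{-1/2}$ and use an invariant IMS partition at scale $\rho$. It then suffices to prove the following for each fixed $K$: if $B$ is a ball with center $x_0$ and radius $\rho$, a space of functions supported in $GB$ with $p[u]\le K\rho^{-2}\|u\|^2$ has dimension at most $C_K$. For bounded $\rho$ this is clear, since $V$ is bounded. So let $\rho$ be large.

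Choose $C_1\ge2$ such that $gB\cap B\ne\emptyset$ implies that $x_0$ is within $C_1\rho$ of the fixed space of $g$. Let $X_a$ be the intersection of all subspaces of the family within $C_1\rho$ of $x_0$. Then $|x_0^a|\le C\rho$.

If $X_a=\{0\}$, the supports lie in $B_{C\rho}$. After discarding $\vN_-$ dimensions, we have $p=|p|$ on the space. Corollary \ref{trap} with $R=\rho$ then bounds its dimension.

Otherwise, $GB$ is a disjoint union of copies of $G_aB$, and $\delta_a\ge\rho$ on $G_aB$. This set lies in the product of a ball of radius $\rho$ in $X_a$ and the ball $\{|x^a|<C\rho\}$. By \eqref{basic},
\[
\|\nabla_au\|^2+p^a[u]\le(K+C)\rho^{-2}\|u\|^2 .
\]
Separate variables in the product, and apply the preceding case to $H^a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $s=2\omega$. By Corollary \ref{trap}, Lemma \ref{heat}(c) and dominated convergence, (T) holds with
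\[
\Theta(\omega)=\dim\vE+\sum_k\frac{e^{-s\mu_k}}{2\sinh s}
=\vN_0+m_1+\sum_{0<\nu<1}m_\nu\frac{\sinh\nu s}{\sinh s}+\frac{\Tr e^{-s\sqrt L}}{2\sinh s}.
\]
By Theorem \ref{rep}, $\sum_j\epsilon_j\Theta_j(\omega)$ converges as $s\to0$. Since $\sinh\nu s/\sinh s\to\nu$, the limit \eqref{beta} exists, and \eqref{rep1} becomes \eqref{lev}.
\end{proof}

It remains to check (R) in concrete situations.

\begin{prop}\label{crit}
An operator satisfying {\rm(R)} has fixed profiles in each of the following cases.

{\rm(a)} $m_\nu\in\{0,n_\nu\}$ for every $\nu\in(0,1)$.

{\rm(b)} The only subspaces are $X$ and $\{0\}$, and $V-q/|x|^2=O(|x|^{-2-\delta})$ with $\delta>0$.

{\rm(c)} $V$ is invariant under translations along a subspace $Y$ fixed by $G$, with $\dim Y\ge2$. In this case $\vN=\{0\}$.

In particular, {\rm(R)} holds for all three-particle systems whose pair potentials have remainders as in {\rm(b)}.
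\end{prop}

\begin{proof}
Part (a) is immediate.

In (b) we may assume $\Sigma=0$, since otherwise $\vG=\{0\}$. Then $L=-\Delta_{\mathbb S^{n-1}}+q+(n/2-1)^2$. For $u\in F_\nu$, the function $w=|x|^{n/2-1}u$ satisfies $-w''+Lw=O(e^{-\delta t})w$. By variation of constants, its projection on $\ker(L-\nu^2)$ is
\[
e^{-\nu t}c(u)+O\big(e^{-(\nu+\delta/2)t}\|u\|_{F_\nu}\big),
\]
where $c$ is linear. By \eqref{growth}, the error is negligible compared with $\|u\|_{(t)}$. So every profile lies in $c(F_\nu)$, and equals it by dimension.

In (c), translations along $Y$ act on the finite-dimensional space $\vN$. If $\vN\neq\{0\}$, they have a joint eigenvector $e^{\zeta\cdot y}\phi(y^\perp)$. Since $\dim Y\ge2$, such a function cannot have positive order.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The subsystem $H_\pi^a$ equals $H^a$ if $a\le\pi$. Otherwise it is $H^{\pi\wedge a}$ plus a free Laplacian in at least $d$ variables. It then has $\vN=\{0\}$ by Proposition \ref{crit}(c), as soon as its own subsystems have fixed profiles. For the same reason, once (R) is known, an operator $H_\pi$ with more than one block has $\vN=\{0\}$. It also satisfies $H_\pi\ge\Sigma$. So only $H$ contributes to the sum in \eqref{lev}.

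(a) We show by induction that, for every subsystem of every $H_\pi$, the form $\hb$ is the direct sum of the free forms $\int|\nabla\varphi_b|^2$ on $H^1$. Suppose this holds for the smaller subsystems. By \eqref{local}, $\h$ is then free. On a channel of dimension $\kappa$, the eigenvalues of $\sqrt L$ are $l+\kappa/2-1$, $l\ge0$. Since $\kappa$ is a positive multiple of $d\notin\{1,3\}$, none of them lies in $(0,1)$. So there is no solution of order in $(0,1)$, the profiles are trivially fixed, and $M=\sqrt L$. By Step 1 of Theorem \ref{vertex}, $\hb$ is the closure of $\h$, extended by zero on $\vE$. This is the free form, because a point has zero capacity when $\kappa\ge2$.

The operator $L_\pi$ is thus the direct sum, over proper $b\le\pi$, of operators which do not depend on $\pi$. Since $\sum_{\pi\ge b}c_\pi=0$, we get $\beta=0$.

(b) For a pair, $\sigma_\infty\subset\{\frac12,\frac32,\dots\}$ and $n_{1/2}\le1$. So the profiles are fixed and $\vE=\{0\}$. Let $e(H^a)$ be the lowest limit in Theorem \ref{structure}(c). Then $\vN(H^a)=\{0\}$ if and only if $e(H^a)\ge2$. This number is additive over the blocks of $a$. It is at least $1$ for a pair, and at least $2$ for a larger proper cluster. By induction on $a$, every nontrivial proper subsystem other than a single pair therefore has $\vN=\{0\}$. So (R) holds, and only the channel $X_a=X$ occurs.

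The constructions \eqref{local} and \eqref{hbar} for the proper subsystems now involve only the geometry, the groups and the list of resonant pairs. The same is true of the operators $L_\pi$, and hence of $\beta$. The last assertion is \eqref{rep2}.
\end{proof}

\begin{remark}
For two identical bosons in $\R^3$, the first three lines of the proof of (b) apply, and \eqref{beta} gives
\[
\beta=\lim_{s\downarrow0}\frac1{4s}\sum_{l\ge0}(-1)^l(2l+1)e^{-s(l+1/2)}=\frac1{16}.
\]
At a zero resonance, the jump of $\xi$ is therefore $\frac12+\frac1{16}$. This is the known value of $2^{-3/2}b_2$, where $b_2$ is the second cluster coefficient of the unitary Bose gas \cite{CW}.
\end{remark}

\begin{remark}
Profiles need not be fixed when the remainder is only $o(|y|^{-2})$. Let $u$ be smooth and positive on $\R$, with $u(y)=\exp(\pm\sin\log\log|y|)$ for large $\pm y$, and put $V=u''/u$. Then $V=o(y^{-2})$, $H\ge0$, and $u$ has order $\frac12$. But the ratio $u(y)/u(-y)$ has no limit as $y\to\infty$.
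\end{remark}

\end{document}
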